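\documentclass[11pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}

\title{Cycloids and the inverse RSK map for the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit formula for the directed landscape on the strip $\R\times[0,1]$ in terms of last passage across the parabolic Airy line ensemble. This solves a problem of Dauvergne and Vir\'ag. The formula comes from a new limit shape theorem: the boundary of the geodesic watermelon with $k$ paths converges to a cycloid. We locate the supporting lines of the watermelon with an error that vanishes before any rescaling. In particular, its half-width is $(3k/(2\pi^2))^{1/3}+o(1)$ in probability. The width was previously known only up to constant factors.
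\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cL$ be the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. It assigns a passage time $\cL(x,s;y,t)$ to each pair of space-time points with $s<t$. It is continuous and satisfies the reverse triangle inequality. A \textbf{path} is a continuous function $\ga:[s,t]\to\R$, and its \textbf{length} is
\begin{equation}\label{E:length}
\|\ga\|=\inf_{s=t_0<\dots<t_j=t}\ \sum_{i=1}^j\cL(\ga(t_{i-1}),t_{i-1};\ga(t_i),t_i),
\end{equation}
where the infimum is over all finite partitions. A path is a \textbf{geodesic} if its length equals the passage time between its endpoints.

Let $\bx,\by\in\R^k$ have nondecreasing coordinates. A \textbf{disjoint $k$-tuple} from $\bx$ to $\by$ consists of paths $\ga_i$ from $(x_i,0)$ to $(y_i,1)$ with $\ga_1<\dots<\ga_k$ on $(0,1)$. The \textbf{extended Airy sheet} $\cS(\bx,\by)$ is the largest total length of such a tuple, and a maximizing tuple is an \textbf{optimizer}. Write $y^k$ for the vector $(y,\dots,y)\in\R^k$. Dauvergne and Zhang \cite{DZ} showed that the functions $\cA_1,\cA_2,\dots$ defined by
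$$
\sum_{i=1}^k\cA_i(y)=\cS(0^k,y^k)
$$
form a \textbf{parabolic Airy line ensemble}. The map from the landscape on the strip $\R\times[0,1]$ to $\cA$ is the scaling limit of the Robinson--Schensted--Knuth (RSK) correspondence.

Dauvergne and Zhang conjectured that this map is almost surely invertible, and Dauvergne and Vir\'ag \cite{DV} proved it. For the analogous map on a half-plane, \cite{DV} gives the inverse explicitly. On the strip, finding an expression for the inverse in terms of last passage on $\cA$ was left open \cite[Problem 1.3]{DV}. Our first theorem gives such an expression.

Last passage on $\cA$ is already known to encode distances between the two sides of the strip. For $x_1\ge0$, let $\cA[\bx\to\by]$ be the multi-point last passage value across $\cA$ of \cite{DZ}. Its $i$th path ends on the top line at $y_i$ and is near line $2x_iz^2$ at location $z$ as $z\to-\infty$; see \cite[Section 3.1]{D} for the normalization of lengths. To allow negative starting points, put $\tilde\cA(y)=\cA(-y)$, and for integers $z\le0$ define an ensemble $\cA^z$ by
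$$
\sum_{i=1}^k\cA^z_i(y)=\tilde\cA[(-z)^k\to(-z-y)^k].
$$
Set $\cA\{\bx\to\by\}=\cA^z[\bx-z^k\to\by-z^k]$ with $z=\lfloor x_1\rfloor\wedge0$. The \textbf{RSK isometry}, in the form of \cite[Theorem 3.3]{D}, says that almost surely
\begin{equation}\label{E:isom}
\cA\{\bx\to\by\}=\cS(\bx,\by)\qquad\text{for all }\bx,\by.
\end{equation}

To reach the interior of the strip we need a cycloid. Define $c:[0,1]\to\R$ by
\begin{equation}\label{E:cycloid}
s=\frac{\phi-\sin\phi\cos\phi}{\pi},\qquad c(s)=\frac{\sin^2\phi}{\pi},\qquad \phi\in[0,\pi].
\end{equation}
This function is strictly concave, and its tangent line at $s\in(0,1)$ is
$$
\ell_s(r)=\frac{1-\phi\cot\phi}{\pi}+r\cot\phi.
$$
Throughout the paper $\ka=\ka_k=(3\pi k/2)^{1/3}$, and $\chi=\E\cA_1(0)$ is the mean of the GUE Tracy--Widom law.

\begin{theorem}\label{T:inverse}
Fix $x,y\in\R$ and $0<s<t<1$. Define the deterministic points
$$
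u_-=x-\ka\ell_s(0),\quad v_-=x-\ka\ell_s(1),\quad u_+=y+\ka\ell_t(0),\quad v_+=y+\ka\ell_t(1).
$$
For every $p,q\in\R$, the limit
\begin{equation}\label{E:D}
D(p,q)=\lim_{k\to\infty}\Big(\cA\{(u_-^k,p,u_+^k)\to(v_-^k,q,v_+^k)\}-\cA\{(u_-^k,u_+^k)\to(v_-^k,v_+^k)\}\Big)
\end{equation}
exists in probability. Almost surely,
\begin{equation}\label{E:inverse}
\cL(x,s;y,t)=\lim_{N\to\infty}\frac1N\sum_{j=1}^N\Big(D(-j,j)+\frac{(j+x)^2}{s}+\frac{(j-y)^2}{1-t}\Big)-\chi\big(s^{1/3}+(1-t)^{1/3}\big).
\end{equation}
\end{theorem}

By continuity, the values \eqref{E:inverse} at rational points give $\cL$ on the closed strip. Like the half-plane inverse in \cite{DV}, the formula first builds a new ensemble from multi-point last passage values and then takes last passage across it. The proof does not use the results of \cite{DV}.

\subsection{Geodesic watermelons}

The points $u_\pm,v_\pm$ are dictated by a geometric theorem. The \textbf{geodesic $k$-watermelon} is the almost surely unique optimizer from $0^k$ to $0^k$. Let $R_k$ be its rightmost path.

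Basu, Ganguly, Hammond and Hegde \cite{BGHH} found that watermelons in solvable lattice models have width of order $k^{1/3}$ in KPZ units. In the landscape, Dauvergne and Syed \cite[Theorem 1.6]{DS} recently proved that $k^{-1/3}\max R_k$ lies between two positive constants outside an event of exponentially small probability. We identify the constant and the whole boundary curve.

\begin{theorem}\label{T:cycloid}
The following limits hold in probability as $k\to\infty$.
\begin{enumerate}
\item (Supporting lines) For every $s\in(0,1)$,
$$
\max_{r\in[0,1]}\big(R_k(r)-\ka\ell_s(r)\big)\to0.
$$
In particular, taking $s=1/2$, we have $\max R_k-(3k/(2\pi^2))^{1/3}\to0$.
\item (Limit shape) $\sup_{r\in[0,1]}|\ka^{-1}R_k(r)-c(r)|\to0$.
\end{enumerate}
\end{theorem}

There is no rescaling in part 1. This precision is what allows deterministic endpoints in Theorem \ref{T:inverse}.

\begin{remark}
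\begin{enumerate}
\item As $s\to0$ we have $\ka c(s)\sim\frac32k^{1/3}s^{2/3}$, and the tangent line with intercept $x$ has slope asymptotic to $\sqrt{k/(2x)}$. This is the parabola in the definition of the Airy sheet in \cite{DOV}.
\item Theorem \ref{T:cycloid} concerns only the boundary. Heuristically, paths with density $\rho$ and velocity $v$ lose length $\rho v^2+\rho^2/2$ per unit area; compare \cite{EK}. This suggests that the density at time $r$ is a parabola vanishing at $\pm\ka c(r)$. We do not prove this.
\end{enumerate}
\end{remark}

\subsection{Adding one path}

Our starting point is the construction of Dauvergne \cite{D}. It applies the difference formula defining $\cA$ to starting points that need not coincide, giving lines
$$
W_\bx\cL_k(y)=\cS((x_1,\dots,x_k),y^k)-\cS((x_1,\dots,x_{k-1}),y^{k-1}).
$$
These lines are the analogue for $\cL$ of a partially sorted last passage environment. Each one measures the gain from adding a single path to an optimizer. We use such gains twice.

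First we take $\bx=(0^{k-1},p)$. The added path should run from $p$ along a tangent to the watermelon, as in the tangent method of Colomo and Sportiello \cite{CS}; see also \cite{Agg}. Optimizing $p$ against a Brownian motion corresponds to a sorted environment with one unsorted line. This has a bordered random matrix model, whose spectral measure gives the cycloid. The $o(1)$ precision comes from a Poincar\'e inequality for that matrix, Lemma \ref{L:var}. It plays the role of the variance identity for stationary models in the work of Cator and Groeneboom \cite{CG} and Bal\'azs, Cator and Sepp\"al\"ainen \cite{BCS}.

Second, \eqref{E:D} is the gain from adding a path between two watermelons. In a bounded window these look like horizontal slits with tips at $(x,s)$ and $(y,t)$. The idea of using large optimizers as slits is due to Dauvergne and Vir\'ag \cite{DV}, who applied it to semi-infinite optimizers. Theorem \ref{T:cycloid} makes it available on the strip.

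\section{Last passage percolation with an extra line}

\subsection{Basics}

Let $W_1,W_2,\dots$ be independent standard Brownian motions. A path across $W$ from $(x,n)$ to $(y,1)$ is a nonincreasing cadlag function $[x,y]\to\{1,\dots,n\}$. Its length is the sum over $i$ of the increment of $W_i$ on the interval where the path equals $i$. Let $W[(\bx,n)\to(\by,1)]$ be the largest total length of paths from $(x_i,n)$ to $(y_i,1)$ that are strictly ordered on the interiors of their common domains.

Fix $2\le k\le n$. Define $\Lambda_1,\dots,\Lambda_n$ and their rescalings $\la_1,\dots,\la_n$ by
$$
\sum_{i=1}^j\Lambda_i=W[(0^j,n)\to(1^j,1)],\qquad\la_i=n^{1/6}(\Lambda_i-2\sqrt n).
$$
For $0\le p\le n^{1/3}/2$, let
$$
G^n_k(p)=n^{1/6}\Big(W\big[((0^{k-1},2pn^{-1/3}),n)\to(1^k,1)\big]-2k\sqrt n\Big)+2n^{1/3}p.
$$
Multi-point Brownian last passage values converge to the extended Airy sheet \cite[Theorems 1.2 and 1.6]{DZ}. In particular, as $n\to\infty$,
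\begin{equation}\label{E:Gconv}
G_k^n(p)\to G_k(p):=\cS((0^{k-1},p),0^k)
\end{equation}
in law, uniformly on compact sets. Let $B$ be an independent two-sided Brownian motion of variance $2$, and define
$$
f(a)=\max_{0\le p\le n^{1/3}/2}\big(B(p)+2ap+G^n_k(p)\big).
$$

For the matrix model, let $b$ be a standard real Gaussian and let $g\in\mathbb C^n$ have independent standard complex Gaussian entries, with $b,g,W,B$ independent. Set
$$
M(a)=\begin{pmatrix}\operatorname{diag}(\Lambda)&g\\ g^*&\sqrt n+an^{1/6}+b\end{pmatrix}.
$$
Let $\mu_1,\dots,\mu_{n+1}$ be its eigenvalues in decreasing order, rescaled in the same way as $\la$. Almost surely $\mu_1>\la_1>\mu_2>\dots>\la_n>\mu_{n+1}$ for all $a$. Put $F(a)=\mu_1+\dots+\mu_k$.

\begin{prop}\label{P:matrix}
For every $a\in\R$, the pairs $(\la,f(a))$ and $(\la,F(a))$ have the same law.
\end{prop}

\begin{proof}
Define $\Lambda'$ in the same way as $\Lambda$, using $n+1$ lines. By \cite{Bar,OC}, $(\Lambda',\Lambda)$ has the law of the spectra of an $(n+1)\times(n+1)$ GUE matrix with entries of variance $1$ and its $n\times n$ corner. The difference $\sum\Lambda'_i-\sum\Lambda_i$ is $W_{n+1}(1)$ in one model and the last diagonal entry in the other. Tilt both laws by the exponential of $\nu$ times this difference, where $\nu=\sqrt n+an^{1/6}$. This gives $W_{n+1}$ the drift $\nu$ and adds $\nu$ to the last diagonal entry. After diagonalizing the corner, the matrix becomes $M(a)$.

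At most one of $k$ disjoint paths from $(0,n+1)$ spends positive time on line $n+1$. Hence
$$
\sum_{i=1}^k\Lambda'_i=\max_{u\in[0,1]}\Big(W_{n+1}(u)+W[((0^{k-1},u),n)\to(1^k,1)]\Big).
$$
Substituting $u=2pn^{-1/3}$ and $B(p)=n^{1/6}(W_{n+1}(u)-\nu u)$ and rescaling gives $f(a)$.
\end{proof}

Let $e$ be the last coordinate vector, let $\psi_i$ be unit eigenvectors of $M(a)$, and let $P$ project onto the span of $\psi_1,\dots,\psi_k$. The function $F$ is convex, and first order perturbation theory gives
\begin{equation}\label{E:Fprime}
F'(a)=n^{1/3}\langle e,Pe\rangle=\sigma((\la_k,\infty)),\qquad\text{where}\quad\sigma=n^{1/3}\sum_i|\langle e,\psi_i\rangle|^2\delta_{\mu_i}.
\end{equation}
We use a subscript $\la$ for conditioning on $\la$, and set $\bar F(a)=\E_\la F(a)=\E_\la f(a)$. By \eqref{E:Fprime} and bounded convergence, $\bar F$ is continuously differentiable. The function $f$ is also convex, and its one-sided derivatives are twice the extreme maximizers in its definition. Therefore for each $a$ the maximizer $p(a)$ is almost surely unique, and
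\begin{equation}\label{E:meanexit}
2\E_\la p(a)=\bar F'(a).
\end{equation}

\subsection{Variance bounds}

\begin{lemma}\label{L:var}
For $a<a'$ and $m\ge0$, we have
\begin{align}
\Var_\la\big(F(a')-F(a)\big)&\le\bar F'(a')-\bar F'(a),\label{E:var1}\\
\Var_\la\big(f(a)-B(m)\big)&\le2\E_\la|p(a)-m|.\label{E:var2}
\end{align}
\end{lemma}

\begin{proof}
Write $g$ in terms of $2n$ standard real Gaussians, and let $\nabla$ be the gradient in these variables. If $Y(b,g)$ is Lipschitz and even in $g$, then every nonconstant term of its Hermite expansion has degree at least $1$ in $b$ or at least $2$ in $g$. Thus
\begin{equation}\label{E:poincare}
\Var Y\le\E(\partial_bY)^2+\tfrac12\E|\nabla Y|^2.
\end{equation}
The function $F(a)$ is even in $g$, and its differential is $n^{1/6}\operatorname{Tr}(P\,dM)$. So
$$
(\partial_bF)^2+\tfrac12|\nabla F|^2=n^{1/3}\|Pe\|^2=F'(a),
$$
and $\Var_\la f(a)=\Var_\la F(a)\le2\E_\la p(a)$ by \eqref{E:meanexit}. Next, differentiate the Cameron--Martin formula for the shift $B\mapsto B+2\ep(\cdot\wedge m)$ on $[0,\infty)$ at $\ep=0$. This gives $\E_\la[f(a)B(m)]=2\E_\la[p(a)\wedge m]$. Since $2p+2m-4(p\wedge m)=2|p-m|$, we obtain \eqref{E:var2}.

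Use primes for the eigenvalues, eigenvectors and projection of $M(a')$. By \eqref{E:poincare}, the left side of \eqref{E:var1} is at most $n^{1/3}\E_\la\|(P'-P)e\|^2$. We have
$$
\|(P'-P)e\|^2=\langle e,(P'-P)e\rangle+2\operatorname{Re}\langle Pe,(I-P')e\rangle.
$$
Computing $\langle\psi_i,(M(a')-M(a))\psi'_j\rangle$ in two ways gives
$$
(\mu'_j-\mu_i)\langle\psi_i,\psi_j'\rangle=n^{1/3}(a'-a)\langle\psi_i,e\rangle\langle e,\psi_j'\rangle.
$$
Therefore
$$
\langle Pe,(I-P')e\rangle=n^{1/3}(a'-a)\sum_{i\le k<j}\frac{|\langle e,\psi_i\rangle|^2|\langle e,\psi'_j\rangle|^2}{\mu'_j-\mu_i}\le0,
$$
because $\mu'_j<\la_k<\mu_i$ in each term. With \eqref{E:Fprime}, this proves \eqref{E:var1}.
\end{proof}

\subsection{The spectral measure}

From now on $k\to\infty$, and \textbf{with high probability} means with probability tending to $1$. Soshnikov \cite{Sos} showed that the number of points $\cA_i(0)$ above $-T$ has mean $\frac{2}{3\pi}T^{3/2}+O(1)$ and variance $O(\log T)$. Hence $\cA_k(0)+\ka^2\to0$ in probability. Each $\la_i$ converges in law to $\cA_i(0)$ as $n\to\infty$. So if $n=n(k)$ grows fast enough, then
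\begin{equation}\label{E:nk}
n\ge k^3,\qquad\text{and with high probability}\quad\la_1\le\ka^2,\quad|\la_k+\ka^2|\le1.
\end{equation}
We assume \eqref{E:nk} for the rest of this section. Fix $s\in(0,1)$, let $\phi$ be as in \eqref{E:cycloid}, and set
$$
a_k=-\ka\cot\phi,\qquad m_k=\ka\ell_s(0),\qquad\text{so that}\quad\ka\ell_s(r)=m_k-a_kr.
$$

\begin{lemma}\label{L:spectral}
For every $\theta\in\R$, we have $F'(a_k+\theta)-2m_k\to2s\theta$ in probability.
\end{lemma}

\begin{proof}
Let $a=a_k+\theta$. Constants in this proof may depend on $s$ and $\theta$. By the Schur complement formula,
\begin{equation}\label{E:schur}
\int\frac{\sigma(dx)}{z-x}=\frac1{w(z)-a},\qquad w(z)=n^{1/3}+zn^{-1/3}-bn^{-1/6}-\sum_{i=1}^n\frac{|g_i|^2}{z-\la_i}.
\end{equation}
We first claim that for $|z|=O(\ka^2)$ and $\eta:=\im z\ge1/2$,
\begin{equation}\label{E:local}
\E|w(z)-\sqrt z|^2\le C\ka/\eta,
\end{equation}
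with the principal square root. Let
$$
v=n^{1/3}+\tfrac12zn^{-1/3}-\sum_i\frac1{z-\la_i},\qquad Q=\E\sum_i|z-\la_i|^{-2}\le\frac{\im\E v}{\eta}.
$$
For $T=\sum_i(Z-\Lambda_i)^{-1}$, Gaussian integration by parts in the GUE gives $\E T^2=Z\,\E T-n$. At $Z=2\sqrt n+zn^{-1/6}$ this reads
$$
\E v^2=\hat z:=z+\tfrac14z^2n^{-2/3}.
$$
The points $\la_i$ are determinantal with a Hermitian kernel, so $\E|v-\E v|^2\le Q$. Hence $|(\E v)^2-\hat z|\le\im\E v/\eta$. Since $\im\sqrt{\hat z}>0$ for large $k$, we have $|\E v+\sqrt{\hat z}|\ge\im\E v$, and so $|\E v-\sqrt{\hat z}|\le1/\eta$. It follows that $Q\le C\ka/\eta$. Finally,
$$
\E|w-v|^2=Q+n^{-1/3}+\tfrac14|z|^2n^{-2/3},\qquad|\sqrt{\hat z}-\sqrt z|\le C|z|^{3/2}n^{-2/3}.
$$
As $n\ge k^3$, these bounds give \eqref{E:local}.

Let $x_*=(|\cot\phi|+2)^2\ka^2$ and $z_0=-\ka^2+i$. Let $\Gamma$ be the polygonal contour with successive vertices $x_*$, $x_*+i\ka^2$, $-\ka^2+i\ka^2$, $z_0$. For large $k$ we have $|\sqrt z-a|\ge\ka/C$ on $\Gamma$.

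Cover $\Gamma\cap\{\eta\ge1\}$ by $O(\log\ka)$ discs, each centred at a point $z$ of this set and of radius $\im z/4$. Apply \eqref{E:local} and the mean value inequality for $|w-\sqrt z|^2$ on the doubled discs. By Markov's inequality and a union bound, with high probability
\begin{equation}\label{E:contour}
|w(z)-\sqrt z|\le(\ka/\eta)^{1/2}\log\ka\qquad\text{on }\Gamma\cap\{\eta\ge1\}.
\end{equation}
We work on this event and the one in \eqref{E:nk}. On the remaining segment $[x_*,x_*+i]$,
$$
|w'(z)|\le n^{-1/3}+\sum_j\frac{|g_j|^2}{|z-\la_j|^2}\le2\im w(x_*+i)=o(\ka).
$$
Thus $w=\sqrt z+o(\ka)$ on all of $\Gamma$. In particular $w(x_*)>a$. The function $w$ increases on $(\la_1,\infty)$ and $w(\mu_1)=a$, so $\sigma$ is supported to the left of $x_*$. Integrating \eqref{E:schur} along $\Gamma$ now gives
\begin{align*}
\int\arg(z_0-x)\,\sigma(dx)=\im\int_\Gamma\frac{dz}{w(z)-a}
&=\im\int_\Gamma\frac{dz}{\sqrt z-a}+O(\ka^{-1/2}\log\ka)\\
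&=2\big(\ka+a\arg(i\ka-a)\big)+o(1).
\end{align*}
The last step uses the antiderivative $2\sqrt z+2a\log(\sqrt z-a)$ and $\sqrt{z_0}=i\ka+O(1/\ka)$.

We pass to a sharp cutoff by Pleijel's method \cite{Pl}. Put $u=x+\ka^2$. Since $|\la_k+\ka^2|\le1$,
$$
\mathbf 1(x>\la_k)-\frac1\pi\arg(z_0-x)=\frac{u}{\pi(1+u^2)}+O\Big(\frac1{1+u^2}\Big).
$$
Also $(z_0-x)^{-1}=-(u+i)/(1+u^2)$. So the $\sigma$-integral of the right side is $O(|w(z_0)-a|^{-1})=O(1/\ka)$. By \eqref{E:Fprime},
$$
F'(a)=2m(a)+o(1),\qquad\text{where}\quad m(a)=\frac{\ka+a\arg(i\ka-a)}{\pi}.
$$
As $\arg(i\ka-a_k)=\phi$, we have $m(a_k)=m_k$ and $m'(a_k)=(\phi-\sin\phi\cos\phi)/\pi=s$. Moreover $m''=O(1/\ka)$. The lemma follows by Taylor expansion.
\end{proof}

Proposition \ref{P:matrix} identifies $f$ and $F$ at only one value of $a$ at a time, so it does not transfer Lemma \ref{L:spectral} to increments of $f$. We use the variance bounds for this.

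\begin{prop}\label{P:increments}
There is an absolute constant $C$ such that for every $\theta\in\R$, with high probability,
\begin{align*}
\E_\la|f(a_k+\theta)-f(a_k)-2m_k\theta-s\theta^2|&\le C\sqrt{1+|\theta|},\\
\E_\la|p(a_k+\theta)-m_k|&\le C(1+|\theta|).
\end{align*}
\end{prop}

\begin{proof}
Let $K=2|\theta|+4$. Since $F'$ is monotone, Lemma \ref{L:spectral} holds uniformly on $[-K,K]$. Therefore with high probability $\la$ satisfies
$$
\p_\la\Big(\sup_{|u|\le K}|F(a_k+u)-F(a_k)-2m_ku-su^2|\le1\Big)\ge\frac12.
$$
Fix such a $\la$ and let $J(u)=\bar F(a_k+u)-\bar F(a_k)-2m_ku$. By \eqref{E:var1} and Chebyshev's inequality,
\begin{equation}\label{E:J}
|J(u)-su^2|\le1+\sqrt{2|J'(u)-J'(0)|},\qquad|u|\le K.
\end{equation}
The function $h(u)=J(u)+J(-u)$ is convex and nondecreasing on $[0,K]$, with $h(0)=0$. By \eqref{E:J},
$$
h(u)\le2u^2+2+2\sqrt{h'(u)}.
$$
Suppose $h(u)>16(u+1)^2$ for some $u\le K-1$. Then $h'\ge h^2/16$ on $[u,u+1]$, so $1/h(u+1)\le1/h(u)-1/16<0$, which is impossible. By convexity it follows that
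$$
h'(u)\le\frac{h(2u+1)}{u+1}\le64(u+1),\qquad0\le u\le|\theta|+1.
$$
Combining this with \eqref{E:J}, for $|u|\le|\theta|+1$ we get
\begin{equation}\label{E:J2}
|J'(u)-J'(0)|\le64(1+|u|),\qquad|J(u)-su^2|\le C\sqrt{1+|u|}.
\end{equation}

Now let $V(u)=\E_\la|p(a_k+u)-m_k|$, which is finite. Since $p(\cdot)$ is nondecreasing, \eqref{E:meanexit} and \eqref{E:J2} give
\begin{equation}\label{E:V}
V(u)\le V(0)+32(1+|u|).
\end{equation}
The variable $Y(u)=f(a_k+u)-f(a_k)-2m_ku$ has conditional mean $J(u)$. Add and subtract $B(m_k)$, and apply \eqref{E:var2} at $a_k+u$ and $a_k$. With \eqref{E:J2} and \eqref{E:V}, this yields
\begin{equation}\label{E:Y}
\E_\la|Y(u)-su^2|\le C\sqrt{1+|u|+V(0)}.
\end{equation}
By convexity of $f$, we have $-Y(-1)\le2(p(a_k)-m_k)\le Y(1)$. Hence $V(0)\le C\sqrt{1+V(0)}$, and $V(0)$ is bounded by an absolute constant. Now take $u=\theta$ in \eqref{E:V} and \eqref{E:Y}.
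\end{proof}

\section{Watermelons in the limit}

\subsection{Preliminaries on the directed landscape}

We use the following known facts.

\begin{itemize}
\item (Symmetries, \cite[Lemma 10.2]{DOV} and \cite[Proposition 1.23]{DV21}) For $m,v\in\R$, the functions $\cL(-x,s;-y,t)$ and
\begin{equation}\label{E:shear}
\cL(x+m+vs,s;y+m+vt,t)+2v(y-x)+v^2(t-s)
\end{equation}
are again directed landscapes.
\item (Shape bound, \cite[Corollary 10.7]{DOV}) There is a random $C<\infty$ such that for all $x,y\in\R$ and $0\le s<t\le1$,
\begin{equation}\label{E:shape}
\Big|\cL(x,s;y,t)+\frac{(y-x)^2}{t-s}\Big|\le C\log^2(2+|x|+|y|).
\end{equation}
\item (Existence, \cite[Theorem 1.7]{DZ}) Almost surely, geodesics and optimizers exist for all endpoints. For fixed endpoints they are almost surely unique.
\end{itemize}

Suppose that a geodesic on $[s,t]\subset[0,1]$ has endpoints in $[-K,K]$, and is at distance $d$ from its chord at time $r$. Three applications of \eqref{E:shape} give $d^2(\frac1{r-s}+\frac1{t-r})\le3C\log^2(2+2K+d)$. So for another random constant $C'$,
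\begin{equation}\label{E:chord}
d\le C'\sqrt{t-r}\,\log(2+K).
\end{equation}

The next lemma is the usual path switching argument behind monotonicity and interlacing, as in \cite{BGHH,DZ}.

\begin{lemma}\label{L:switch}
\begin{enumerate}[label=(\roman*)]
\item If $\ga,\ga'$ are paths on the same interval, then $\|\ga\wedge\ga'\|+\|\ga\vee\ga'\|=\|\ga\|+\|\ga'\|$.
\item Let $\omega,\tau$ be optimizers with $j$ and $j'$ paths, and let $d\ge\max(0,j'-j)$. Suppose that $\omega_i\le\tau_{i+d}$ at times $0$ and $1$ for $1\le i\le j'-d$. For all these $i$, replace $\omega_i$ by $\omega_i\wedge\tau_{i+d}$ and $\tau_{i+d}$ by $\omega_i\vee\tau_{i+d}$. The resulting tuples are again optimizers.
\end{enumerate}
\end{lemma}

\begin{proof}
Refining a partition can only decrease the sum in \eqref{E:length}. Every partition has a refinement in which $\ga-\ga'$ never has strictly opposite signs at consecutive points. On such a partition, the sums for the two pairs of paths have the same total. This proves (i). In (ii), the new tuples are disjoint and have the original endpoints. Their combined length is unchanged by (i), so both are optimal.
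\end{proof}

Recall the function $G_k$ from \eqref{E:Gconv}.

\begin{lemma}\label{L:monotone}
Let $\tau$ be an optimizer from $(0^{k-1},p_0)$ to $0^k$, where $p_0\ge0$. If $r\in(0,1]$ and $z\le\tau_k(r)$, then $G_k(p)-\cL(p,0;z,r)$ is nondecreasing in $p\ge p_0$.
\end{lemma}

\begin{proof}
Let $p_0\le p<p'$. By Lemma \ref{L:switch}(ii) with $d=0$, there is an optimizer $\tau'\ge\tau$ from $(0^{k-1},p)$ to $0^k$. A geodesic from $(p',0)$ to $(z,r)$ must meet $\tau'_k$. Exchange the parts of these two paths before their first meeting. This produces a disjoint tuple from $(0^{k-1},p')$ to $0^k$ and a path from $(p,0)$ to $(z,r)$. Hence $G_k(p')+\cL(p,0;z,r)\ge G_k(p)+\cL(p',0;z,r)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:cycloid}}

Fix $s\in(0,1)$ and write $\ell(r)=\ka\ell_s(r)=m_k-a_kr$. With $B$ independent of $\cL$, define
\begin{align}
\Psi(\theta)&=\max_{p\ge0}\big(B(p)+2(a_k+\theta)p+G_k(p)\big),\label{E:Psi}\\
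H_{z,r}(\theta)&=\max_{p\in\R}\big(B(p)+2(a_k+\theta)p+\cL(p,0;\ell(r)+z,r)\big).\label{E:H}
\end{align}
Both maxima are attained, by \eqref{E:shape} and the bound $G_k(p)\le\cS(0^{k-1},0^{k-1})+\cL(p,0;0,1)$. We will locate the watermelon by comparing the increments of these two functions.

\begin{lemma}\label{L:compare}
Fix $\ep>0$. For $\theta>0$, let $E_k(\theta)$ be the event that
\begin{align*}
|\Psi(\theta)-\Psi(-\theta)-4\theta m_k|&\le\ep\theta,\\
|H_{z,r}(\theta)-H_{z,r}(-\theta)-4\theta(m_k+z)|&\le\ep\theta\qquad\text{for }z=\pm\ep\text{ and all }r\in(0,1].
\end{align*}
Then $\lim_{\theta\to\infty}\liminf_{k\to\infty}\p(E_k(\theta))=1$. Moreover, for fixed $\theta\in\R$, the largest distance from $m_k$ to a maximizer in \eqref{E:Psi} or \eqref{E:H}, over $z=\pm\ep$ and $r\in(0,1]$, is tight in $k$.
\end{lemma}

\begin{proof}
Fix $\theta$. Choose $T_k$ with $T_k-m_k\to\infty$ so that with high probability the maxima defining $\Psi(0)$ and $\Psi(\theta)$ are attained in $[0,T_k]$. By \eqref{E:Gconv}, we can choose $n(k)$ satisfying \eqref{E:nk}, and couplings, so that $\sup_{[0,T_k]}|G_k^n-G_k|\to0$ in probability. By Proposition \ref{P:increments}, $p(a_k)$ and $p(a_k+\theta)$ also lie in $[0,T_k]$ with high probability. The same proposition then gives
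\begin{equation}\label{E:Psibound}
\limsup_{k\to\infty}\p\big(|\Psi(\theta)-\Psi(0)-2m_k\theta-s\theta^2|>u\big)\le\frac{C\sqrt{1+|\theta|}}u,\qquad u>0.
\end{equation}
Applying this at $\pm\theta$ handles the first inequality in $E_k(\theta)$. Every maximizer $p$ in \eqref{E:Psi} satisfies $\Psi(\theta)-\Psi(\theta-1)\le2p\le\Psi(\theta+1)-\Psi(\theta)$. So \eqref{E:Psibound} also gives tightness for these maximizers.

Next, let $\hat\cL$ be the landscape \eqref{E:shear} with $m=m_k$ and $v=-a_k$, and let $\hat B(u)=B(m_k+u)-B(m_k)$. The law of $(\hat B,\hat\cL)$ does not depend on $k$. Put $p=m_k+u$. Up to a term independent of $u$ and $\theta$, the expression maximized in \eqref{E:H} is
$$
2\theta(m_k+z)+\theta^2r-\frac{(u-z-\theta r)^2}{r}+\Big[\hat B(u)+\hat\cL(u,0;z,r)+\frac{(u-z)^2}r\Big].
$$
By \eqref{E:shape}, the bracket is at most $C(1+|u|)^{2/3}$ in absolute value, for a random $C$ whose law is independent of $k$. This gives tightness of the maximizers. It also shows that the left side of the second inequality in $E_k(\theta)$ is $O(\theta^{2/3})$ as $\theta\to\infty$, with a constant depending only on $C$ and $\ep$.
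\end{proof}

We prove the upper bound in Theorem \ref{T:cycloid}.1 for a larger family of optimizers, since the lower bound will need this.

\begin{lemma}\label{L:upper}
Let $\ep>0$, and let $p_k\ge0$ be random points with $m_k-p_k\to\infty$ in probability. With high probability, every optimizer $\tau$ from $(0^{k-1},p_k)$ to $0^k$ satisfies $\tau_k\le\ell+\ep$ on $[0,1]$.
\end{lemma}

\begin{proof}
Fix $\theta>0$. By Lemma \ref{L:compare}, we may assume that $p_k<m_k$ and that all the maximizers considered there for $\pm\theta$ exceed $p_k$. Suppose that $\tau_k(r)>\ell(r)+\ep$ for some $r$, necessarily positive. Write $H=H_{\ep,r}$. We claim that
\begin{equation}\label{E:super}
\Psi(\theta)+H(-\theta)\ge\Psi(-\theta)+H(\theta).
\end{equation}
Let $p_-$ be a maximizer for $\Psi(-\theta)$ and $p_+$ a maximizer for $H(\theta)$.

If $p_-\ge p_+$, then \eqref{E:super} follows by adding
$$
\Psi(\theta)\ge\Psi(-\theta)+4\theta p_-,\qquad H(-\theta)\ge H(\theta)-4\theta p_+.
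$$
If $p_-<p_+$, let $d(p)=G_k(p)-\cL(p,0;\ell(r)+\ep,r)$. Then
$$
\Psi(\theta)\ge H(\theta)+d(p_+),\qquad H(-\theta)\ge\Psi(-\theta)-d(p_-),
$$
and $d(p_+)\ge d(p_-)$ by Lemma \ref{L:monotone}. So \eqref{E:super} holds in both cases. It cannot hold on $E_k(\theta)$. Letting $k\to\infty$ and then $\theta\to\infty$ completes the proof.
\end{proof}

Apply Lemma \ref{L:upper} with $p_k=0$ and with $s\pm\delta$ in place of $s$. By strict concavity of $c$, we have $\ell_{s-\delta}<\ell_s$ on $[0,s-\delta]$ and $\ell_{s+\delta}<\ell_s$ on $[s+\delta,1]$. Therefore for every small $\delta>0$,
\begin{equation}\label{E:slit}
\max_{|r-s|\ge\delta}\big(R_k(r)-\ell(r)\big)\to-\infty\qquad\text{in probability.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:cycloid}, part 1]
The upper bound is Lemma \ref{L:upper} with $p_k=0$. For the lower bound, fix $\ep,\theta>0$ and suppose that
\begin{equation}\label{E:gap}
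R_k\le\ell-2\ep\qquad\text{on }[0,1].
\end{equation}
Let $p_+$ be the largest maximizer for $\Psi(\theta)$. Apply Lemma \ref{L:switch}(ii) with $d=1$ to an optimizer from $(0^{k-1},p_+)$ to $0^k$ and the watermelon. This gives an optimizer $\tau$ from $(0^{k-1},p_+)$ to $0^k$ with $\tau_{k-1}\le R_k$.

Let $\rho$ be the first time at which $\tau_k\le\ell-\ep$. It exists because $\tau_k(1)=R_k(1)$. If $\rho=0$, then $\Psi(\theta)-\Psi(-\theta)\le4\theta p_+\le4\theta(m_k-\ep)$, and $E_k(\theta)$ fails. So assume that $\rho>0$, in which case $\tau_k(\rho)=\ell(\rho)-\ep$.

Fix a small $\delta>0$. Since $p_+-m_k$ is tight and $\ell_{s+\delta}(0)>\ell_s(0)$, Lemma \ref{L:upper} applies to $\tau$ with $s+\delta$ in place of $s$. With high probability it gives
$$
\tau_k(s+\delta)\le\ka c(s+\delta)+1<\ell(s+\delta)-\ep,
$$
and so $\rho\le s+\delta$.

Write $H=H_{-\ep,\rho}$. Let $p_-$ be a maximizer for $H(-\theta)$, and let $\ga$ be a geodesic from $(p_-,0)$ to $(\tau_k(\rho),\rho)$. Then $\ga-\ell$ is an $\hat\cL$-geodesic from a tight starting point to $(-\ep,\rho)$. By \eqref{E:chord}, there is a tight sequence $C_k$, not depending on $\delta$, such that
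$$
|\ga-\ell|\le C_k\quad\text{on }[0,\rho],\qquad|\ga(r)-\ell(r)+\ep|\le C_k\sqrt\delta\quad\text{for }s-\delta\le r\le\rho.
$$
Use \eqref{E:slit} before time $s-\delta$ and \eqref{E:gap} after it. We obtain $\ga>R_k\ge\tau_{k-1}$ on $[0,\rho]$, except on an event whose probability vanishes as $k\to\infty$ and then $\delta\to0$.

When this holds, $p_->0$ and we may replace $\tau_k|_{[0,\rho]}$ by $\ga$ without losing disjointness. Hence
$$
G_k(p_-)\ge G_k(p_+)-\cL(p_+,0;\tau_k(\rho),\rho)+\cL(p_-,0;\tau_k(\rho),\rho).
$$
Adding $B(p_-)+2(a_k-\theta)p_-$ to both sides gives
$$
\Psi(-\theta)\ge H(-\theta)+G_k(p_+)-\cL(p_+,0;\tau_k(\rho),\rho)\ge H(-\theta)+\Psi(\theta)-H(\theta).
$$
This is impossible on $E_k(\theta)$. So the upper limit of the probability of \eqref{E:gap} is at most $\limsup_k\p(E_k(\theta)^c)$. Now let $\theta\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cycloid}, part 2]
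The function $c$ is a uniform limit of minima of finitely many of its tangent lines. So the upper bound follows from part 1.

For the lower bound, fix $0<s_1<\dots<s_j<1$, and let $r_i$ maximize $R_k-\ka\ell_{s_i}$. By part 1 and \eqref{E:slit}, $r_i\to s_i$ and $\ka^{-1}R_k(r_i)\to c(s_i)$ in probability. Put $r_0=0$ and $r_{j+1}=1$.

On $[r_i,r_{i+1}]$, let $\ga$ be a geodesic with the same endpoints as $R_k$. Replacing $R_k$ by $R_k\vee\ga$ on this interval keeps the watermelon disjoint, so it cannot increase the length. By Lemma \ref{L:switch}(i), $R_k\wedge\ga$ is therefore a geodesic. By \eqref{E:chord}, $R_k$ lies at most $O(\log k)$ to the left of its chord on this interval. Thus $\ka^{-1}R_k$ is asymptotically bounded below by the linear interpolation of $c$ at $0,s_1,\dots,s_j,1$. Refining the mesh completes the proof.
\end{proof}

\section{Inverting RSK}

Fix $x,y$ and $0<s<t<1$. We will show that $D(p,q)$ equals the passage time around two slits,
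\begin{equation}\label{E:twoslit}
U_{p,q}(x,s;y,t)=\max_{x'\ge x,\ y'\le y}\big(\cL(p,0;x',s)+\cL(x',s;y',t)+\cL(y',t;q,1)\big).
\end{equation}
By \eqref{E:shape} and continuity of $\cL$, this maximum is attained and is continuous in $(x,s;y,t)$.

\begin{prop}\label{P:twoslit}
For every $p,q\in\R$, the limit \eqref{E:D} exists in probability and equals $U_{p,q}(x,s;y,t)$.
\end{prop}

\begin{proof}
Let $D_k$ be the difference in \eqref{E:D}. By \eqref{E:isom}, it is a difference of two values of $\cS$. Let $\alpha$ be the optimizer from $u_-^k$ to $v_-^k$, and let $\beta$ be the optimizer from $u_+^k$ to $v_+^k$. By the symmetries of $\cL$, their inner paths satisfy
$$
\alpha_k\overset d=x+(R_k-\ka\ell_s),\qquad\beta_1\overset d=y-(R_k-\ka\ell_t).
$$
So Theorem \ref{T:cycloid}.1 and \eqref{E:slit} give the following limits in probability, for every small $\delta>0$:
\begin{equation}\label{E:tips}
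\max\alpha_k\to x,\quad\max_{|r-s|\ge\delta}\alpha_k(r)\to-\infty,\quad\min\beta_1\to y,\quad\min_{|r-t|\ge\delta}\beta_1(r)\to\infty.
\end{equation}
Since $s\ne t$, with high probability $\alpha_k<\beta_1$ everywhere. On this event $\omega=(\alpha,\beta)$ is an optimizer from $(u_-^k,u_+^k)$ to $(v_-^k,v_+^k)$.

For the lower bound on $D_k$, fix $\ep>0$. Concatenate three geodesics to obtain a path $\ga$ from $(p,0)$ to $(q,1)$ with
$$
\ga(s)\ge x+\ep,\qquad\ga(t)\le y-\ep,\qquad\|\ga\|=U_{p,q}(x+\ep,s;y-\ep,t).
$$
This path is continuous and does not depend on $k$. By \eqref{E:tips}, with high probability $\alpha_k<\ga<\beta_1$. Inserting $\ga$ into $\omega$ then gives $D_k\ge U_{p,q}(x+\ep,s;y-\ep,t)$.

For the upper bound, let $\tau$ be an optimizer from $(u_-^k,p,u_+^k)$ to $(v_-^k,q,v_+^k)$. Apply Lemma \ref{L:switch}(ii) to $(\omega,\tau)$ with $d=1$ and then to $(\tau,\omega)$ with $d=0$, each time keeping only the change to $\tau$. After this we have $\alpha_k\le\tau_{k+1}\le\beta_1$. The other $2k$ paths of $\tau$ have total length at most that of $\omega$, so
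$$
D_k\le\|\tau_{k+1}\|\le U_{p,q}(\alpha_k(s_k),s_k;\beta_1(t_k),t_k),
$$
where $s_k$ maximizes $\alpha_k$ and $t_k$ minimizes $\beta_1$. By \eqref{E:tips}, the argument on the right converges in probability to $(x,s;y,t)$. The proposition follows from continuity of $U_{p,q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:inverse}]
It remains to prove \eqref{E:inverse}. Let $(x_j,y_j)$ attain the maximum in \eqref{E:twoslit} for $(p,q)=(-j,j)$. Compare it with $(x,y)$ using \eqref{E:shape}. For $j>|x|+|y|$ and a random constant $C$, we get
$$
(x_j-x)^2+2(j+x)(x_j-x)+(y-y_j)^2+2(j-y)(y-y_j)\le C\log^2(2+j+|x_j|+|y_j|).
$$
All terms on the left are nonnegative, so $x_j\to x$ and $y_j\to y$ almost surely. Next, Lemma \ref{L:switch}(i) applied to crossing geodesics gives
\begin{align*}
\cL(-j,0;x_j,s)-\cL(-j,0;x,s)&\le\cL(0,0;x_j,s)-\cL(0,0;x,s),\\
\cL(y_j,t;j,1)-\cL(y,t;j,1)&\le\cL(y_j,t;0,1)-\cL(y,t;0,1).
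\end{align*}
Both right sides tend to $0$. Since $(x,y)$ is itself allowed in \eqref{E:twoslit}, Proposition \ref{P:twoslit} shows that almost surely
\begin{equation}\label{E:split}
D(-j,j)=\cL(-j,0;x,s)+\cL(x,s;y,t)+\cL(y,t;j,1)+o(1).
\end{equation}

We remove the outer terms by averaging, as in the proof of \cite[Theorem 1.5]{D}. The sequences
$$
\cL(-j,0;x,s)+\frac{(j+x)^2}s\qquad\text{and}\qquad\cL(y,t;j,1)+\frac{(j-y)^2}{1-t}
$$
are rescaled stationary Airy processes sampled along arithmetic progressions. Their means are $s^{1/3}\chi$ and $(1-t)^{1/3}\chi$. They are ergodic because the Airy process is mixing \cite[equation (5.15)]{PS}. Averaging \eqref{E:split} over $j\le N$ and applying the ergodic theorem gives \eqref{E:inverse}.
\end{proof}

\end{document}
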